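\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\Irr}{{\rm Irr}}
\newcommand{\FPdim}{{\rm FPdim}}
\newcommand{\Vect}{{\rm Vec}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\ind}{{\rm ind}}
\newcommand{\St}{{\rm St}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Zb}{\overline{\mathbb{Z}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ot}{\otimes}

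\begin{document}

\title[A Feit--Higman theorem for fusion categories]
{Factorizations of higher length and a Feit--Higman theorem for fusion categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study factorizations $\B=\A\C\A\cdots=\C\A\C\cdots$ of length $m$ of a fusion category $\B$. For $m=2$ these are Gelaki's factorizations, and for finite groups they are the flag-transitive generalized $m$-gons. Let $1+s$ and $1+t$ be the indices of $\A\cap\C$ in $\A$ and $\C$, and exclude the dihedral case $s=t=1$. We prove that $m$ is bounded by an absolute constant. If $m\ge 3$ and $s=t$, which is automatic for odd $m$, we prove that $m\in\{3,4,6\}$ and that $s$ is a rational integer or a real quadratic unit. In particular, no fusion category has a thick Bruhat decomposition of type $H_3$ or $H_4$. The intersection $\A\cap\C$ is arbitrary, and no unitary or pivotal structure is assumed.
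\end{abstract}

\maketitle

\section{Introduction}

Two subgroups $G_1,G_2$ of a finite group $G$ define a bipartite graph, whose vertices are the cosets of $G_1$ and $G_2$ and whose edges are the cosets of $G_1\cap G_2$. This graph is complete bipartite precisely when $G=G_1G_2$. More generally, it is called a {\em generalized $m$-gon} if it has diameter $m$ and girth $2m$. The theorem of Feit and Higman \cite{FH} says that if all vertices have valency at least $3$, then $m\in\{2,3,4,6,8\}$. It is the reason why finite thick buildings of rank at least $3$ and irreducible type have crystallographic Weyl groups.

The case $m=2$ was extended to fusion categories by Gelaki \cite{G}; see \cite{MPP,ENO2} for later work on exact factorizations. Longer relations between two fusion subcategories have been studied mainly when one of them is the Fibonacci category, following a question of Bisch and Haagerup. Izumi, Morrison and Penneys \cite{IMP} constructed a category generated by two Fibonacci objects satisfying a braid relation of length $m=3$, and ruled out $4\le m\le 10$ in the unitary case. Liu \cite{L} ruled out all $m\ge 4$. Recently He and Liu \cite{HL1,HL2} used formal codegrees to remove the unitarity assumption, and showed that the Grothendieck ring of a category generated by Fibonacci objects is a Hecke ring. In these results the subcategories intersect trivially and the Hecke parameters are known in advance. Amalgamation over a common subcategory is proposed as a subject for future work in \cite[Section 1.2]{IMP}.

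The purpose of this paper is to treat arbitrary subcategories with an arbitrary intersection. Let $\A,\C\subseteq\B$ be fusion categories and let $\D:=\A\cap\C$. We call $(\A,\C)$ a {\em factorization of length $m$} if $\B=\A\C\A\cdots=\C\A\C\cdots$, with $m$ factors in each product, and there is no shorter relation between $\A$ and $\C$ (Definition \ref{def}). Its {\em parameters} $s,t\ge 1$ are given by
$$1+s=\frac{\FPdim(\A)}{\FPdim(\D)},\qquad 1+t=\frac{\FPdim(\C)}{\FPdim(\D)}.$$
When $s=t=1$ every length occurs, because of the dihedral groups. Suppose then that $m\ge3$, $s\ge t$ and $s>1$. In Theorem \ref{main} we prove the following.
\begin{itemize}
\item If $s=t$, and in particular if $m$ is odd, then $m\in\{3,4,6\}$, and $s$ is a rational integer or a real quadratic unit.
\item If $t=1$, then $m\in\{4,6,8,12\}$.
\item If $s$ and $t>1$ are rational integers, then $m\in\{3,4,6,8\}$.
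\item In every case, $m\le 120$.
\end{itemize}
The three lists are sharp, and both kinds of parameter occur in the first statement. The restriction on $s$ has no analogue for $m=2$, where $s$ can have arbitrarily large degree. We do not expect the bound $120$ to be sharp: we have not excluded even lengths $10\le m\le 120$ when $s>t>1$ and $s,t$ are not both rational.

The classical proofs \cite{FH,KS} rest on the rationality of certain multiplicities. This is lost for fusion categories, where the field $\QQ(s,t)$ may well contain $\cos(2\pi/m)$. We replace it by an integrality property of the Galois twists of the canonical trace on the Grothendieck ring. This gives congruences between the conjugates of $\sqrt{st}$ and its powers, and total positivity makes the modulus too large for them to hold.

Section 2 collects background material. In Section 3 we attach a Hecke algebra to a factorization of length $m$. In Section 4 we twist its trace and derive the congruences. In Section 5 we prove the main theorem, apply it to Bruhat decompositions of arbitrary rank (Corollary \ref{tits}), and pose two questions.

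\section{Preliminaries}

We work over $\mathbb C$ and use \cite{EGNO} for the general theory. We write $\Zb$ for the ring of algebraic integers, and divisibility always refers to this ring. We let $\Gamma:={\rm Gal}(\overline{\QQ}/\QQ)$, $\zeta_m:=e^{2\pi i/m}$ and $[e]_q:=1+q+\dots+q^{e-1}$.

\subsection{Regular elements}\label{reg}
Let $\B$ be a fusion category, and write $d_X:=\FPdim(X)$. For a full abelian subcategory $\E\subseteq\B$ put
$$R_\E:=\sum_{X\in\Irr(\E)}d_XX,\qquad |\E|:=\sum_{X\in\Irr(\E)}d_X^2 .$$
As in \cite{G}, $\E\E'$ denotes the full abelian subcategory spanned by the summands of the objects $X\ot Y$ with $X\in\E$, $Y\in\E'$.

Let $\C\subseteq\B$ be a fusion subcategory and $\M\subseteq\B$ a right $\C$-submodule category. Since $R_\B Y=d_YR_\B$, we have $R_\M Y=d_YR_\M$ for $Y\in\C$. If $\M$ is indecomposable, uniqueness of the Frobenius--Perron eigenvector gives
\begin{equation}\label{fp}
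XR_\C=\frac{|\C|}{|\M|}\,d_XR_\M,\qquad X\in\M .
\end{equation}

The numbers $d_X$ are real cyclotomic integers, hence totally real, and $|\B|/|\C|\in\Zb$ \cite[Section 8]{ENO1}. An algebraic integer is a {\em $d$-number} if the ideal it generates in $\Zb$ is $\Gamma$-stable. By \cite[Corollary 1.3]{O1}, $|\B|$ is a $d$-number. Hence so is $|\B|/|\C|$.

\subsection{Formal codegrees}\label{cod}
The algebra $K:=\Gr(\B)\ot\mathbb C$ is semisimple. Let $\tau:K\to\mathbb C$ be the coefficient of $\one$. Then
$$\tau=\sum_{E}\frac{1}{f_E}\Tr_E,$$
where $E$ runs over the simple $K$-modules and $f_E\in\Zb$ are the {\em formal codegrees} \cite{O1}.

Suppose that $\B$ is spherical. Let $F:\Z(\B)\to\B$ be the forgetful functor, and let $S$ be the $S$-matrix of $\Z(\B)$ divided by $\dim(\B)$. We will use two facts.
\begin{enumerate}
\item[(a)] For each $E$ there is a simple $Z_E\in\Z(\B)$ such that $S_{\one,Z_E}=1/f_E$ and, for all simple $Y\in\Z(\B)$, the element $F(Y)$ acts on $E$ by the scalar $f_ES_{Y,Z_E}$ \cite[Theorem 2.13]{O2}.
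\item[(b)] For each $\sigma\in\Gamma$ there are a simple $Y\in\Z(\B)$ and a sign $\epsilon$ such that $\sigma(S_{\one,Z})=\epsilon S_{Y,Z}$ for all simple $Z$ \cite{dBG,CG}, \cite[Appendix]{ENO1}.
\end{enumerate}

An arbitrary $\B$ has a sphericalization $\tilde\B\to\B$ \cite[Remark 3.1, Proposition 5.14]{ENO1}. Every simple $X\in\B$ has two simple lifts $\tilde X$ and $\delta\tilde X$, where $\delta$ is central in $\Gr(\tilde\B)$ and $\delta^2=\one$. The simple modules over $\Gr(\tilde\B)\ot\mathbb C$ on which $\delta=1$ are the simple $K$-modules $E$, and their formal codegrees for $\tilde\B$ are $2f_E$ \cite[Section 3.2]{O1}.

\subsection{Dihedral Hecke algebras}\label{hecke}
Let $W=\langle a,c\rangle$ be the dihedral Coxeter group of order $2m$. Let $s,t>0$, with $s=t$ if $m$ is odd. The Hecke algebra $H_m(s,t)$ is generated by $T_a,T_c$, subject to the braid relation of length $m$ and
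$$T_a^2=(s-1)T_a+s,\qquad T_c^2=(t-1)T_c+t .$$
It is semisimple, with basis $\{T_w\}_{w\in W}$ and trace $\tr(T_w):=\delta_{w,1}$. Set
$$q:=\sqrt{st},\qquad x:=q+q^{-1},\qquad y:=\frac{s+t}{q},\qquad c_j:=\zeta_m^j+\zeta_m^{-j}.$$
The following can be found in \cite{KS} and \cite[Section 8.3]{GP}. The linear characters send $(T_a,T_c)$ to $(s,t)$, to $(-1,-1)$ and, for even $m$, to $(s,-1)$ and $(-1,t)$. The first two are denoted $\ind$ and $\St$. The other irreducible characters $\chi_j$, $0<j<m/2$, have degree $2$. In $\chi_j$ the eigenvalues of $T_a$ are $s,-1$, those of $T_c$ are $t,-1$, and those of $T_aT_c$ are $q\zeta_m^{\pm j}$. We have $\tr=\sum_\chi\mu_\chi\chi$, where
\begin{equation}\label{mu}
\mu_\ind=\frac1P,\qquad \mu_\St=\frac{q^m}{P},\qquad
\mu_j:=\mu_{\chi_j}=\frac{4-c_j^2}{m(x-c_j)(y+c_j)} .
\end{equation}
Here $P:=\sum_w\ind(T_w)$. Thus $P=(1+q)[m]_q$ if $s=t$, and $P=(1+s)(1+t)[n]_{st}$ if $m=2n$.

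\subsection{Sizes of algebraic numbers}
For $\alpha\in\overline\QQ$ let $N(\alpha)$ be the geometric mean of the absolute values of its conjugates. This mean can be taken over the Galois group of any Galois number field containing $\alpha$. So $N$ is multiplicative and $\Gamma$-invariant, and $N(\alpha)\le N(\beta)$ whenever $\alpha,\beta\in\Zb$ and $\alpha$ divides $\beta\ne0$. Put
$$\theta(u,v):=(u-v)(uv-1)=uv\big((u+u^{-1})-(v+v^{-1})\big).$$

\begin{lemma}\label{height}
Let $q>1$ be a totally positive algebraic integer, and let $M>1$ be the geometric mean of the numbers $\max(1,\sigma(q))$. Let $q_1,q_2$ be conjugates of $q$, and let $i,j\ge1$, $e\ge2$. Then
$$N(\theta(q_1^i,q_2^j))\le M^{2i+2j},\qquad N([e]_q)>M^{e-1},$$
and $\theta(q_1^i,q_2^j)\ne0$ if $i\ne j$.
\end{lemma}

\begin{proof}
For $u,v>0$ we have $|\theta(u,v)|\le\max(1,u)^2\max(1,v)^2$ and $[e]_u>\max(1,u)^{e-1}$. This gives the inequalities. The number $M$ is the absolute Weil height of $q$, so $q_1^i=q_2^{\pm j}$ implies $M^i=M^j$.
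\end{proof}

\section{Factorizations of length $m$}

Let $\A,\C\subseteq\B$ be fusion subcategories, neither containing the other, and let $\D:=\A\cap\C$. Write $\A=\D\oplus\B_a$ and $\C=\D\oplus\B_c$ as abelian categories. A {\em word} is an alternating sequence $u=u_1\cdots u_r$ of the symbols $a,c$. Its length is $|u|:=r$ and its reverse is $\bar u$. We put $\B_u:=\B_{u_1}\cdots\B_{u_r}$ and $\B_\emptyset:=\D$.

\begin{definition}\label{def}
The pair $(\A,\C)$ is a {\em factorization of $\B$ of length $m\ge2$} if

(i) $\B=\A\C\A\cdots=\C\A\C\cdots$, with $m$ factors in each product, and

(ii) $\one\notin\B_u$ for every word $u$ with $0<|u|<2m$.

\noindent Its {\em parameters} are $s:=|\B_a|/|\D|$ and $t:=|\B_c|/|\D|$.
\end{definition}

By Subsection \ref{reg}, $s$ and $t$ are totally positive algebraic integers, and $1+s$ and $1+t$ are $d$-numbers.

\begin{example}\label{ex}
(i) For $m=2$ condition (ii) always holds, so we recover the factorizations $\B=\A\C$ of \cite{G}.

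(ii) The pair $\Vect(G_1),\Vect(G_2)\subseteq\Vect(G)$ is a factorization of length $m$ if and only if the coset graph is a generalized $m$-gon. The maximal parabolic subgroups of the finite groups of types $A_2,B_2,G_2$ give $m=3,4,6$ with $s=t$, and type ${}^2F_4$ gives $m=8$. Subdividing the edges of a self-dual polygon of type $A_2$, $B_2$ or $G_2$, and adjoining a duality to the group, gives $m=6,8,12$ with $t=1$.

(iii) For any fusion category $\E\ne\Vect$, the subcategories $\E\boxtimes\Vect$ and $\Vect(\ZZ/2)$ of $(\E\boxtimes\E)\rtimes\ZZ/2$ form a factorization of length $4$ with $s=|\E|-1$ and $t=1$.

(iv) The composite of two Fibonacci categories with a braid relation of length $3$, constructed in \cite{IMP}, has $m=3$ and $s=t=(3+\sqrt5)/2$.
\end{example}

From now on $(\A,\C)$ is a factorization of length $m$. We do not assume that $\B_a$ and $\B_c$ are indecomposable $\D$-bimodule categories.

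\begin{lemma}\label{cells}
For $|u|\le m$ the category $\B_u$ depends only on the image $w$ of $u$ in $W$, and $\B=\bigoplus_{w\in W}\B_w$.
\end{lemma}

\begin{proof}
We have $\D\B_u=\B_u\D=\B_u$ and $\B_u^*=\B_{\bar u}$. Also $\B_a\B_a\subseteq\D\oplus\B_a$, and likewise for $c$.

Let $u\ne v$ be words with $|u|+|v|<2m$. We claim that $\one\notin\B_{\bar u}\B_v$, that is, $\B_u\cap\B_v=0$. If $\bar uv$ is alternating, this is condition (ii). Otherwise $u$ and $v$ begin with the same symbol, say $u=au'$ and $v=av'$. Then
$$\B_{\bar u}\B_v\subseteq\B_{\bar u'}\B_{v'}+\B_{\bar u'av'},$$
and the claim follows by induction.

A product of $m$ factors taken from $\D,\B_a,\B_c$ lies in $\sum_{|u|<m}\B_u$, unless it is $\B_v$ for one of the two words $v$ of length $m$. So by (i) and the claim, each of these two categories $\B_v$ is the complement of $\bigoplus_{|u|<m}\B_u$ in $\B$.
\end{proof}

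\begin{theorem}\label{H}
The elements $T_w:=R_{\B_w}/|\D|$ span a subalgebra $H$ of $K$ with unit $T_1$, and they are the standard basis of $H\cong H_m(s,t)$. We have $\tr=|\D|\,\tau|_H$ and $P=|\B|/|\D|$. Moreover $s,t\ge1$, and $s=t$ if $m$ is odd.
\end{theorem}

\begin{proof}
Each $\B_w$ is a $\D$-bimodule subcategory, so $T_1T_w=T_wT_1=T_w$. From $R_\A^2=|\A|R_\A$ we get $T_a^2=(s-1)T_a+sT_1$. The coefficients of $T_a^2$ are nonnegative, so $s\ge1$. The same holds for $T_c$.

Let $uc$ be a word of length at most $m$. We show that $T_uT_c=T_{uc}$. Let $Z\in\Irr(\B_{uc})$, let $\M\subseteq\B$ be the indecomposable right $\C$-submodule category containing $Z$, and put $\lambda:=|\C|/|\M|$. There is a simple object $X\in\M\cap\B_u$. By Lemma \ref{cells}, the $\B_u$-component of $XR_\C$ is $XR_\D$. Taking dimensions in (\ref{fp}) we obtain
$$\lambda\,|\M\cap\B_u|=|\D| .$$
By Frobenius reciprocity, the coefficient of $Z$ in $R_{\B_u}R_{\B_c}$ is the dimension of the $\B_u$-component of $ZR_{\B_c}$. Since $ZR_\D$ is supported on $\B_{uc}$, this is also the $\B_u$-component of $ZR_\C$. By (\ref{fp}) its dimension is $\lambda d_Z|\M\cap\B_u|=|\D|d_Z$. Hence $T_uT_c=T_{uc}$, and the same argument applies with $a$ in place of $c$.

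Thus the braid relation holds. Applying $\FPdim$ to it gives $s=t$ for odd $m$. The $T_w$ are linearly independent by Lemma \ref{cells}, so $H\cong H_m(s,t)$. The formulas for $\tr$ and $P$ follow from $\tau(T_w)=\delta_{w,1}/|\D|$ and $\ind=\FPdim|_H$.
\end{proof}

\section{Galois twists of the trace}

For $\sigma\in\Gamma$ we conjugate the weights of $\tau$ and $\tr$, but not the characters:
$$\tau^\sigma:=\sum_E\frac{1}{\sigma(f_E)}\Tr_E,\qquad \tr^\sigma:=\sum_\chi\sigma(\mu_\chi)\chi .$$
The next lemma uses the Galois conjugate of the unit object of $\Z(\B)$, as does Ostrik's proof that formal codegrees are $d$-numbers \cite{O1}.

\begin{lemma}\label{twist}
For every fusion category $\B$ and every $X\in\B$, the number $\tau^\sigma(X)$ is a nonnegative rational integer.
\end{lemma}

\begin{proof}
Suppose first that $\B$ is spherical. By facts (a) and (b) of Subsection \ref{cod},
$$\tau^\sigma(X)=\epsilon\sum_ES_{Y,Z_E}\Tr_E(X)=\epsilon\sum_E\frac{\Tr_E(F(Y)X)}{f_E}=\epsilon\,\tau(F(Y)X).$$
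Since $\tau^\sigma(\one)=\sigma(\tau(\one))=1$, we have $\epsilon=1$, and the assertion follows. In general, for simple $X$, the number $\tau^\sigma(X)$ equals the twisted trace of $\tilde X+\delta\tilde X$ in the sphericalization $\tilde\B$.
\end{proof}

Let $H_{\Zb}$ be the $\Zb$-span of the $T_w$. It is a subring of $H$.

\begin{theorem}\label{int}
For all $\sigma\in\Gamma$ and $w\in W$, the number $\tr^\sigma(T_w)$ is a nonnegative real algebraic integer. Consequently,
\begin{equation}\label{key}
\sum_\chi\mu_\chi\,\sigma(\chi(T))\in\Zb\qquad\text{for all }T\in H_{\Zb},\ \sigma\in\Gamma .
\end{equation}
\end{theorem}

\begin{proof}
Let $n_{E,\chi}\in\ZZ$ be the multiplicity of $\chi$ in the $H$-module $T_1E$. Since $\tr=|\D|\,\tau|_H$, we have $\mu_\chi=|\D|\sum_En_{E,\chi}/f_E$. Therefore
$$\tr^\sigma(T_w)=\sigma(|\D|)\,\tau^\sigma(T_w)=\frac{\sigma(|\D|)}{|\D|}\sum_{X\in\Irr(\B_w)}d_X\,\tau^\sigma(X).$$
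The factor in front is a positive unit, because $|\D|$ is a totally positive $d$-number. So the first assertion follows from Lemma \ref{twist}. To get (\ref{key}), apply $\sigma$ to $\tr^{\sigma^{-1}}(T)\in\Zb$.
\end{proof}

\begin{corollary}\label{field}
Every $\mu_\chi$ lies in $\QQ(s,t)$.
\end{corollary}

\begin{proof}
Let $\sigma$ fix $s$ and $t$. The element $\sum_wT_w$ acts by $P$ in $\ind$ and by zero in the other irreducible representations. Hence $\sum_w\tr^\sigma(T_w)=P/\sigma(P)=1$. All the terms are nonnegative and $\tr^\sigma(T_1)=1$. Thus $\tr^\sigma=\tr$, and $\sigma$ fixes every $\mu_\chi$.
\end{proof}

We now turn (\ref{key}) into congruences. When $\sigma$ is understood, we write $\alpha'$ for $\sigma(\alpha)$. Note that $q^m=1$ in $\Zb/([m]_q)$.

\begin{definition}\label{adm}
An algebraic integer $q$ is {\em $m$-admissible} if, whenever $\sigma\in\Gamma$ and $\sigma(\zeta_m)=\zeta_m^\ell$, the element $q'$ is invertible in $\Zb/([m]_q)$ and
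$$q'+q'^{-1}=q^\ell+q^{-\ell}\quad\text{in }\Zb/([m]_q).$$
\end{definition}

An $m$-admissible number is $e$-admissible for every divisor $e$ of $m$, since $[e]_q$ divides $[m]_q$.

\begin{lemma}\label{equal}
If $s=t$, then $q=s$ is $m$-admissible.
\end{lemma}

\begin{proof}
Let $\sigma(\zeta_m)=\zeta_m^\ell$ with $0<\ell<m$, and put $U:=T_aT_c$. By Definition \ref{def}(ii), $\tr(U^\ell)=0$. If $\chi\ne\ind,\St$, then the eigenvalues of $U$ in $\chi$ have the form $q\xi$ with $\xi^m=1$, so $\sigma(\chi(U))=q'q^{-\ell}\chi(U^\ell)$. Subtracting $q'q^{-\ell}\tr(U^\ell)=0$, we find
$$\sum_\chi\mu_\chi\sigma(\chi(U))=\frac{q'^2-q'q^\ell}{P}+\frac{q^m(1-q'q^{-\ell})}{P}.$$
By (\ref{key}), $[m]_q$ divides $q'^2-q'(q^\ell+q^{m-\ell})+q^m$. This is the assertion.
\end{proof}

Let $D_k\in\ZZ[z]$ be the polynomial with $D_k(v+v^{-1})=v^k+v^{-k}$.

\begin{lemma}\label{unequal}
Let $m=2n\ge4$ and $\Delta:=[n]_{st}$. Then $\Delta$ is a $d$-number, and all conjugates of $q$ are invertible in $\Zb/(\Delta)$. If $\sigma(\zeta_m)=\zeta_m^\ell$, then
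\begin{equation}\label{quad}
(x'-D_\ell(x))\,(y'+D_\ell(x))=0\quad\text{in }\Zb/(\Delta).
\end{equation}
In particular, if $t=1$ then $s$ is $n$-admissible.
\end{lemma}

\begin{proof}
The numbers $P$, $1+s$ and $1+t$ are $d$-numbers, hence so is $\Delta$. Since $\Delta$ is coprime to $q$, it is coprime to every conjugate of $q$. Put $\mathcal O:=\Zb[1/q,1/q']$. Then $x,y,x',y'\in\mathcal O$ and $\mathcal O/(\Delta)=\Zb/(\Delta)$.

The element $A:=(T_a+T_1)(T_c+T_1)$ acts by $q(x+y)$ in $\ind$ and by zero in the other linear characters. In $\chi_j$ it has rank at most $1$ and trace $q(c_j+y)$. Applying (\ref{key}) to the powers $A^r$, $r\ge1$, we see that
$$\mu_\ind\,p(x')+\sum_{j=1}^{n-1}\mu_j\,p(c_j')\in\mathcal O$$
for every $p\in\mathcal O[z]$ divisible by $z+y'$. Choose $k$ with $k\ell\equiv1 \pmod m$, so that $c_j'=D_\ell(c_j)$ and $D_k(c_j')=c_j$. Take
$$p(z):=(x'-z)(y'+z)(y+D_k(z)),$$
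and put $g(z):=(x'-D_\ell(z))(y'+D_\ell(z))$. By (\ref{mu}) we get
\begin{equation}\label{path}
\sum_{j=1}^{n-1}\omega_j\,\frac{g(c_j)}{x-c_j}\in\mathcal O,\qquad\text{where }\omega_j:=\frac{4-c_j^2}{2n}.
\end{equation}
The measure $\sum_j\omega_j\delta_{c_j}$ is the spectral measure of the path with $n-1$ vertices at an end vertex. So its moments are rational integers, and
$$\sum_{j=1}^{n-1}\frac{\omega_j}{x-c_j}=\frac{q^{n-1}-q^{1-n}}{q^n-q^{-n}}=\frac{q\,[n-1]_{st}}{\Delta}.$$
Since $(g(z)-g(x))/(x-z)\in\mathcal O[z]$, we may replace $g(c_j)$ by $g(x)$ in (\ref{path}). Hence $q[n-1]_{st}\,g(x)\in\Delta\mathcal O$. As $\Delta=1+q^2[n-1]_{st}$, this proves (\ref{quad}).

If $t=1$, then $y=x$ and $q^2=s$. In this case (\ref{quad}) reads $x'^2=D_\ell(x)^2$, that is, $s'+s'^{-1}=s^\ell+s^{-\ell}$.
\end{proof}

\section{The Feit--Higman theorem for fusion categories}

We first determine when admissibility is possible. The idea of comparing the conjugates of an algebraic number with its powers is familiar from lower bounds for heights \cite{D}.

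\begin{lemma}\label{nt}
Let $q>1$ be a totally positive algebraic integer such that $1+q$ is a $d$-number. If $q$ is $m$-admissible and $m\ge3$, then $m\in\{3,4,6\}$, and $q$ is a rational integer or a real quadratic unit of norm $1$.
\end{lemma}

\begin{proof}
Put $x:=q+q^{-1}$. All conjugates of $x$ are greater than $2$. The assertion about $q$ is equivalent to $x\in\QQ$.

Suppose that $m\notin\{3,4,6\}$. Then $m$ has a divisor $e$ which is odd and at least $5$, or equals $8$ or $12$. We show that $q$ is not $e$-admissible. Every $\ell$ prime to $e$ arises from some $\sigma\in\Gamma$.

{\em Case 1: $e\ge7$ is odd.} Take $\ell=2$. Then $[e]_q$ divides $\theta(q',q^2)$. By Lemma \ref{height}, this number is nonzero and
$$N(\theta(q',q^2))\le M^6<N([e]_q),$$
which is impossible.

{\em Case 2: $e=5$.} Take $\ell=2$. Modulo $[5]_q=q^2(x^2+x-1)$ we have $x'=x^2-2=-x-1$. So $[5]_q$ divides the nonzero algebraic integer $qq'(x+x'+1)$, and therefore $N(x^2+x-1)\le N(x+x'+1)$. But for real $u,v>2$,
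$$5(u+v+1)<(2u+1)(2v+1),\qquad (2u+1)^2<5(u^2+u-1).$$
Hence $5N(x+x'+1)<N(2x+1)^2<5N(x^2+x-1)$, a contradiction.

{\em Case 3: $e=8$.} Take $\ell=3$. Modulo $(1+q^2)(1+q^4)=q^3x(x^2-2)$ we have $x'=x^3-3x=-x$. So this number divides $qq'(x+x')\ne0$. As $N(q)\ge1$, we get $N(x)N(x^2-2)\le N(x+x')$. But $u+v<uv$ and $u<u^2-2$ for $u,v>2$. Hence $N(x+x')<N(x)^2<N(x)N(x^2-2)$, a contradiction.

{\em Case 4: $e=12$.} Every $\ell$ prime to $12$ satisfies $2\ell\equiv\pm2\pmod{12}$. Squaring the congruence in Definition \ref{adm}, we see that $[12]_q$ divides $\theta(q'^2,q^2)$ for every $\sigma$. Since $N(\theta(q'^2,q^2))\le M^8<N([12]_q)$, this number is zero, and $q'=q^{\pm1}$. Thus $x\in\QQ$. Now take $\ell=5$. Modulo $1+q^6$ we have $x=x'=q^5+q^{-5}=-x$, so $1+q^6$ divides $2(1+q^2)$. Therefore $q^4-q^2+1=q^2(x^2-3)$ divides $2$. If $q\in\ZZ$, this number is an integer $\ge13$. Otherwise $q$ is a unit and $x^2-3$ is an integer $\ge6$. Both are impossible.

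So $m\in\{3,4,6\}$, and $q$ is $e$-admissible for $e=3$ or $e=4$. Put $r:=1$ in the first case and $r:=0$ in the second, so that $q(x+r)$ divides $[e]_q$. Let $\sigma\in\Gamma$ and
$$\theta:=(q-q')(qq'-1)=qq'(x-x').$$
Since $\ell\equiv\pm1\pmod e$, the number $q(x+r)$ divides $\theta$. Since $1+q$ is a $d$-number, $q\equiv q'\equiv-1$ modulo $1+q$, so $(1+q)^2=q(x+2)$ also divides $\theta$. These two divisors are coprime to $q$, and their difference is $(2-r)q$. Hence their product divides $(2-r)\theta$. If $x'\ne x$, it follows that
$$2N(x-x')\ge N(x+2)N(x+r)>N(x)^2.$$
This is impossible, because $2|u-v|<uv$ for $u,v>2$. Thus $x\in\QQ$.
\end{proof}

Here is our main result.

\begin{theorem}\label{main}
Let $(\A,\C)$ be a factorization of length $m\ge3$ of a fusion category, with parameters $s\ge t$ and $s>1$.

(i) If $s=t$, and in particular if $m$ is odd, then $m\in\{3,4,6\}$, and $s$ is a rational integer or a real quadratic unit of norm $1$.

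(ii) If $t=1$, then $m\in\{4,6,8,12\}$. Unless $m=4$, the parameter $s$ is a rational integer or a real quadratic unit of norm $1$.

(iii) If $s,t\in\ZZ$ and $t>1$, then $m\in\{3,4,6,8\}$.

(iv) In all cases, $m\le120$.
\end{theorem}

\begin{proof}
Part (i) follows from Theorem \ref{H} and Lemmas \ref{equal} and \ref{nt}. So in the remaining parts we may assume that $m=2n$. Part (ii) follows from Lemma \ref{unequal} and Lemma \ref{nt}, applied to $s$ and $n$.

(iii) Corollary \ref{field} supplies the rationality used in \cite{FH,KS}, and we finish as in the classical case. By (\ref{mu}),
$$\frac{1}{m\mu_j}=1+\frac{xy-4+(x-y)c_j}{4-c_j^2}\in\QQ,\qquad 0<j<n .$$
Here $xy=(1+st)(s+t)/(st)$ is rational and greater than $4$, and $c_{n-j}=-c_j$. Adding and subtracting the expressions for $j$ and $n-j$, we get $c_j^2\in\QQ$ and $(x-y)c_j\in\QQ$. As $c_1^2=2+2\cos(2\pi/n)$, we have $n\in\{2,3,4,6\}$. If $n=6$, then $c_1=\sqrt3$ and $c_2=1$, which forces $x=y$. But $x-y=(s-1)(t-1)/q\ne0$.

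(iv) Suppose that $n>60$. Put $Q:=st>1$ and $\Delta:=[n]_Q$. Since $\Delta$ is a $d$-number, $\Gamma$ acts on $\Zb/(\Delta)$, and every conjugate of $Q$ is an $n$-th root of unity in this ring.

We claim that for every $\ell$ prime to $n$ there is a conjugate $Q_\ell$ of $Q$ such that $z_\ell:=Q_\ell^{\ell}+Q_\ell^{-\ell}$ satisfies
\begin{equation}\label{roots}
(z_\ell+2-x^2)(z_\ell+2-y^2)=0\quad\text{in }\Zb/(\Delta).
\end{equation}
Replacing $\ell$ by $\ell+n$ if necessary, we may assume that $\ell$ is prime to $m$. Choose $\sigma$ with $\sigma(\zeta_m)=\zeta_m^\ell$, and apply $\sigma^{-1}$ to (\ref{quad}). We get $(x-v)(y+v)=0$, where $v:=D_\ell(\sigma^{-1}(x))$. Hence $(v^2-x^2)(v^2-y^2)=0$, which is (\ref{roots}) for $Q_\ell:=\sigma^{-1}(Q)$.

Let $i<j$ be the two smallest primes not dividing $n$. Then $z_1,z_i,z_j$ are roots of the same monic quadratic polynomial over $\Zb/(\Delta)$, so their Vandermonde determinant vanishes. This means that $\Delta$ divides
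$$\Theta:=\theta(Q_1,Q_i^i)\,\theta(Q_1,Q_j^j)\,\theta(Q_i^i,Q_j^j).$$
By Lemma \ref{height}, applied to $Q$, we have $\Theta\ne0$ and
$$M^{n-1}<N(\Delta)\le N(\Theta)\le M^{4(1+i+j)} .$$
Therefore
\begin{equation}\label{last}
n\le4(1+i+j).
\end{equation}
Since $n>60$, we have $i+j>14$, so $j\ge11$. If $j=11$, then either $i=5$ and $42\mid n$, or $i=7$ and $30\mid n$. In both cases $n\ge84$, while (\ref{last}) gives $n\le76$. If $j\ge13$, let $p\ge7$ be the second largest prime below $j$. All primes below $j$ but one divide $n$, so $n\ge30p$. By Bertrand's postulate $i<2p$ and $j<4p$, so (\ref{last}) gives $n<24p$. This contradiction shows that $n\le60$.
\end{proof}

By Example \ref{ex}, all the lengths listed in (i)--(iii) occur, irrational parameters occur in (i), and the exception $m=4$ in (ii) is necessary.

Now let $(W,I)$ be any finite Coxeter system, with length function $l$. A {\em Bruhat decomposition} of $\B$ of type $W$ is a decomposition $\B=\bigoplus_{w\in W}\B_w$ into nonzero full abelian subcategories, such that $\B_1$ and all $\B_1\oplus\B_r$, $r\in I$, are fusion subcategories, and $\B_w\B_r=\B_{wr}$ whenever $l(wr)>l(w)$. It is {\em thick} if $q_r:=|\B_r|/|\B_1|>1$ for all $r\in I$.

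\begin{corollary}\label{tits}
Let $\B$ be a fusion category with a thick Bruhat decomposition of irreducible type $W$.

(i) If $W$ has rank at least $3$, then $W$ is a Weyl group. That is, types $H_3$ and $H_4$ do not occur.

(ii) If $W$ is simply laced of rank at least $2$, then
$$\FPdim(\B)=\FPdim(\B_1)\sum_{w\in W}q^{l(w)},$$
where $q$ is a rational integer or a real quadratic unit of norm $1$.
\end{corollary}

\begin{proof}
Each $\B_w$ is the product of the $\B_r$ along any reduced expression of $w$. Hence $\B_w^*=\B_{w^{-1}}$ and $\B_w\B_r\subseteq\B_w\oplus\B_{wr}$. Let $a\ne c$ be in $I$, and let $m$ be the order of $ac$. Then $\bigoplus_{w\in\langle a,c\rangle}\B_w$ is a fusion subcategory, and the pair $(\B_1\oplus\B_a,\B_1\oplus\B_c)$ satisfies Definition \ref{def}(i) in it. A nonempty alternating product of fewer than $2m$ factors $\B_a,\B_c$ has the form $\B_u^*\B_v$ with $u\ne v$ in $\langle a,c\rangle$, so it does not contain $\one$. Thus the pair is a factorization of length $m$.

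By Theorem \ref{main}(i), $m\ne5$, which proves (i). In (ii), all the $q_r$ are equal to a single number $q$, which is of the stated form by Theorem \ref{main}(i). The argument in the proof of Theorem \ref{H} gives $R_{\B_w}R_{\B_r}=|\B_1|R_{\B_{wr}}$ for $l(wr)>l(w)$. Hence $|\B_w|=q^{l(w)}|\B_1|$.
\end{proof}

\begin{question}
(i) Is $m\in\{2,3,4,6,8\}$ whenever $s,t>1$? By Theorem \ref{main}, a counterexample would have even length $m\le120$ and distinct parameters, at least one of them irrational.

(ii) Which real quadratic units occur in Theorem \ref{main}(i) for $m=4$ and $m=6$?
\end{question}

\end{document}
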